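\documentclass[10pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gh}{\mathcal{G}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Zl}{\mathbb{Z}/\ell}
\newcommand{\Zln}{\mathbb{Z}/\ell^{\nu}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\hEt}{\hat{\mathrm{Et}}\,}
\newcommand{\hHp}{\hat{\mathcal{H}}_{\ast}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\uMap}{\underline{\mathrm{Map}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\colim}{\mathrm{colim}}
\newcommand{\two}{\langle 2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
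\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Unstable \'etale realization and the Bott element}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Inverting the Bott element is known to impose \'etale descent on algebraic
cobordism, and on other motivic spectra, with finite coefficients. We show that
this happens before any stabilization. If a motivic space is local for an
unstable Bott map, then its double loop spaces satisfy \'etale descent and its
fundamental groups inject into the \'etale ones. This range is optimal.

Over an algebraically closed field we deduce that the $\ell$-adic \'etale
realization of $2$-connected motivic spaces is the localization at the Bott
equivalences. In particular, inverting the Bott element on a single Thom space
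of $MGL$ yields unstable \'etale cobordism.
\end{abstract}

\section{Introduction}
Thomason \cite{thomason} compared algebraic with \'etale K-theory by inverting a
Bott element, and Levine \cite{levine} did the same for motivic cohomology.
Quick \cite{quick} constructed a stable \'etale realization functor and used it
to treat cobordism. His Theorem 1.2 says that $MGL^{\ast,\ast}(U;\Zln)[\beta^{-1}]$
is the \'etale cobordism of $U$, for $U$ smooth over an algebraically closed field
of characteristic different from $\ell$. It assumed a spectral sequence which is
now available \cite{hoyois}.

Elmanto, Levine, Spitzweck and {\O}stv{\ae}r \cite{elso} extended this theorem
to $MGL$-modules over general bases. Bachmann, Elmanto and {\O}stv{\ae}r
\cite{beo} extended it to all motivic spectra. Bachmann, Burklund and Xu
\cite{bbx} gave comparison ranges in terms of the cohomological dimension.
Together with Bachmann's rigidity theorem \cite{bachmann}, these results explain
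the lower row of the following picture, in which everything is completed at $\ell$:
$$\begin{array}{ccc}
\mbox{motivic spaces} & \stackrel{?}{\longrightarrow} & \mbox{\'etale homotopy types}\\
\downarrow & & \downarrow\\
\mbox{motivic spectra} & \stackrel{\beta^{-1}}{\longrightarrow} &
\mbox{stable \'etale homotopy types.}
\end{array}$$
The upper row raises three questions. Can the Bott element be inverted on a
motivic space? Does this impose \'etale descent? Is the result the \'etale
realization?

The Bott element does have an unstable form. Let
$\Lambda=\Z[1/\ell,\mu_{\ell^{\infty}}]$. Over $\Lambda$, the group $\Z[1/\ell]$
acts on $\Gm$ through $\Z[1/\ell]/\Z\cong\mu_{\ell^{\infty}}$. The homotopy
quotient $\Gh$ receives maps from both circles of motivic homotopy theory:
$$\Gm \longrightarrow \Gh \longleftarrow S^1.$$
With $\Zln$-coefficients the first map is a stable equivalence and the second is
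$\beta$. We call a motivic space {\em Bott-local} if it inverts both, see
Definition \ref{defn}. We call a scheme {\em bounded} if it is noetherian of
finite dimension and the $\ell$-cohomological dimensions of its residue fields
are bounded. Our main result is the following.

\begin{theorem}\label{A}
Let $S$ be a quasi-compact quasi-separated $\Lambda$-scheme. Let $X$ be a
Bott-local motivic space over $S$ and let $X_{\et}$ be its \'etale sheafification.
For every $U\in\Sm/S$ and every $x\in X(U)$, the map
$$\pi_n(X(U),x)\longrightarrow\pi_n(X_{\et}(U),x)$$
is bijective for $n\geq 2$ and injective for $n=1$. If $S$ is bounded, the same
holds for the \'etale hypersheafification.
\end{theorem}

There is no hypothesis of connectivity or nilpotence on $X$, and the range
depends neither on $U$ nor on $S$. One might hope that $X$ itself satisfies
descent. This is false: over every algebraically closed field of characteristic
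different from $\ell$, the map can fail to be surjective for $n=1$
(Example \ref{example}).

Applied to the spaces of a Bott-inverted spectrum, Theorem \ref{A} gives back the
stable descent theorem over such bases. It also sharpens it, since it is enough
to know one multiplication by $\beta$, in one weight and in a range of degrees.

\begin{cor}\label{oneweight}
Let $E$ be a motivic spectrum over a bounded $\Lambda$-scheme $S$ and fix
$m,q\in\Z$. Suppose that
$$\beta:E^{p,q-1}(U;\Zln)\longrightarrow E^{p,q}(U;\Zln)$$
is bijective for all $U\in\Sm/S$ and all $p\leq m$. Then the map from
$E^{p,q}(U;\Zln)$ to the \'etale hypersheafified theory of weight $q$ is bijective
for $p<m$ and injective for $p=m$.
\end{cor}

For the third question we return to the setting of \cite{quick}. Let $\hEt$ be the
\'etale realization, with values in the pointed $\Zl$-homotopy category $\hHp$ of
profinite spaces. A {\em Bott equivalence} is a map inverted by all Bott-local
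spaces.

\begin{theorem}\label{B}
Let $k$ be an algebraically closed field of characteristic different from $\ell$.
\begin{enumerate}
\item A map of pointed $2$-connected motivic spaces over $k$ is a Bott equivalence
if and only if it induces an isomorphism on $H^{\ast}_{\et}(-;\Zl)$.
\item Every pointed $2$-connected motivic space $A$ admits a Bott equivalence
$A\to A[\beta^{-1}]$ to the $2$-connected cover of a Bott-local space, unique up
to equivalence. Evaluation at $k$ is an equivalence from the $\infty$-category of
these covers to that of pointed $2$-connected $\ell$-complete spaces.
\item If the groups $H^j_{\et}(A;\Zl)$ are finite, then for $U\in\Sm/k$ and $n\geq3$
$$\pi_n\big(A[\beta^{-1}](U)\big)\cong\Hom_{\hHp}(S^n\wedge\hEt U_+,\hEt A).$$
\end{enumerate}
\end{theorem}

The Thom space $MGL_r$ is $(r-1)$-connected and realizes to $\widehat{MU}(r)$, see
the proof of \cite[Proposition 3.11]{quick}. Hence Quick's comparison holds one
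space at a time: for $r,n\geq3$,
$$\pi_n\big(MGL_r[\beta^{-1}](U)\big)\cong
\Hom_{\hHp}(S^n\wedge\hEt U_+,\widehat{MU}(r)).$$

Two limitations should be noted. Unlike \cite{beo}, we assume that the base
contains all $\ell$-power roots of unity. Moreover, Theorem \ref{B}(1) is false for
connected spaces (Example \ref{example}), and we have not decided whether it holds
for all simply connected ones.

The closest unstable results known to us are the following. Asok, Bachmann,
Elmanto and Hopkins \cite{abeh} proved the real counterpart: on connected spaces,
inverting $\rho:S^0\to\Gm$ is the real \'etale localization. Mattis \cite{mattis}
proved a rigidity theorem for $\ell$-complete motivic spaces which already satisfy
\'etale descent, under a nilpotence hypothesis.

The proof of Theorem \ref{A} has two steps. The first gives descent in high
degrees, in a range depending on the cohomological dimension. It combines the
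slice convergence theorem of \cite{beo} with the suspension theorem of Asok,
Bachmann and Hopkins \cite{abh}. The idea of deducing hyperdescent from a uniform
nilpotence statement goes back to \cite{thomason} and \cite{cm}. The second step
is a direct argument with norm forms, which lowers the range to the optimal one.
Theorem \ref{B} needs in addition an unstable version of the rigidity argument of
Suslin \cite{suslin} and Gabber \cite{gabber}.

Section 2 introduces Bott-local spaces. Section 3 proves Theorem \ref{A} and
Corollary \ref{oneweight}, and Section 4 proves Theorem \ref{B}.

\section{Bott-local spaces}
\subsection{The Bott map}
All schemes are quasi-compact and quasi-separated over $\Lambda$. Every prime
$p\neq\ell$ is unramified and finitely decomposed in $\Lambda$, so $\Lambda$ is a
Dedekind ring. Its residue fields have $\ell$-cohomological dimension at most one.
Schemes of finite type over $\Lambda$, or over any bounded scheme, are bounded
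\cite[II, \S\S3.3, 4.2]{serre}.

A motivic space over $S$ is an $\A^1$-invariant Nisnevich sheaf of spaces on
$\Sm/S$. Limits and colimits are homotopy limits and colimits. For a presheaf $Y$
we write $X(Y)=\Map(Y,X)$ and $X^Y=X(Y\times-)$. The pullback of $X$ to $U$ is
$X_U$, and $\pi_nX(U)$ is the homotopy group of the space $X(U)$. We put
$T=\A^1/\Gm$.

Fix primitive $\ell^n$-th roots of unity $\zeta_n\in\Lambda$ with
$\zeta_{n+1}^{\ell}=\zeta_n$. Let $e:\Z[1/\ell]\to\Gm$ send $\ell^{-n}$ to $\zeta_n$.
Then $\Gh$ is the presheaf of Picard groupoids of the two-term complex
$[\Z[1/\ell]\stackrel{e}{\to}\Gm]$. The subcomplexes $[0\to\Gm]$ and $[\Z\to0]$ give
pointed maps
$$\Gm\stackrel{i}{\longrightarrow}\Gh\stackrel{b}{\longleftarrow}S^1,$$
which commute with the power maps $[n]$.

\begin{defn}\label{defn}
A motivic space $X$ over $S$ is {\em Bott-local} if for every $U\in\Sm/S$ the maps
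$X(U\times\Gm)\leftarrow X(U\times\Gh)\to X(U\times S^1)$ are equivalences.
\end{defn}

Bott-local spaces are closed under limits, smooth pullback and $X\mapsto X^Y$.
Bott equivalences are closed under colimits, finite products, smash products and
arbitrary base change. Let $X$ be pointed and Bott-local. Since
$T\simeq S^1\wedge\Gm$ and $\A^r-0\simeq S^{r-1}\wedge\Gm^{\wedge r}$, we have
\begin{equation}\label{spheres}
\uMap_{\ast}(T,X)\simeq\Omega^2X,\qquad
\uMap_{\ast}(\A^r-0,X)\simeq\Omega^{2r-1}X.
\end{equation}
Elements $g\in\pi_1X(S)$ correspond bijectively to classes of pointed maps
$\xi_g:\Gm\to X$, and $\xi_g\circ[n]\simeq\xi_{g^n}$.

An abelian group is called {\em complete} if it is derived $\ell$-complete.
Cokernels of maps of complete groups are complete. A complete group has no
nonzero $\ell$-divisible subgroup.

\begin{lemma}\label{complete}
Let $X$ be pointed and Bott-local. Every homomorphism $\Z[1/\ell]\to\pi_1X(U)$ is
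trivial, and $\pi_nX(U)$ is complete for $n\geq2$.
\end{lemma}
\begin{proof}
The map $i$ is $\Gm$-equivariant. On homotopy orbits it gives
$\ast\to B\Z[1/\ell]$. This is a colimit of the maps $\Gm^n\times i$, hence a Bott
equivalence. So the limit of $\Omega X(U)$ along the $\ell$-th power map is
contractible, and the Milnor sequence gives both assertions.
\end{proof}

\subsection{Finite coefficients}
\begin{lemma}\label{moore}
Let $P=S^5\cup_{\ell^{\nu}}e^6$. Then $P\wedge i$ is a motivic equivalence.
\end{lemma}
\begin{proof}
As $\Z[1/\ell]=\bigcup\ell^{-n}\Z$, the space $\Gh$ is the colimit of the mapping
tori of the rotations $r_n$ of $\Gm$ by $\zeta_n$. Let $C$ be the cofibre of $i$.
Then $\Sigma^2C$ is a sequential colimit of copies of $Y=\Sigma^3(\Gm)_+$ along the
maps $1+r_n+\dots+r_n^{\ell-1}$.

Rotations act on the cofibre sequence $\Sigma^2T\to Y\stackrel{q}{\to}S^3$,
trivially on $S^3$. Each $\zeta_n$ is a square $c^2$, and $\mathrm{diag}(c,c^{-1})$ is
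a product of elementary matrices. So $r_n$ is freely homotopic to the identity on
$T\simeq\Pro^1$, hence homotopic to the identity on $\Sigma^2T$. It follows that
$r_n-1$ factors through $q$. Since $q(r_m-1)=0$, we get $(r_n-1)(r_m-1)=0$.

Composition of suspensions is bilinear. Hence each transition map equals $\ell$
modulo an ideal of square zero, and a composite of two of them is divisible by
$\ell$. The identity of $P'=S^2\cup_{\ell^{\nu}}e^3$ has $\ell$-power order, so
$P'\wedge\Sigma^2C\simeq\ast$. Thus $P'\wedge\Sigma^3i$ is an equivalence.
\end{proof}

We obtain a Bott equivalence between compact objects
$$v=(P\wedge i)^{-1}(P\wedge b):P\wedge S^1\longrightarrow P\wedge\Gm.$$
The formula $x\mapsto e(x/\ell^{\nu})$ maps the complex defining $\Gh$ to
$[\Gm\stackrel{\ell^{\nu}}{\to}\Gm]$. It extends the Kummer torsor from $\Gm$ to
$\Gh$, with monodromy $\zeta_{\nu}$ along $b$. So the stabilization of $v$ acts on
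cohomology with $\Zln$-coefficients as the Bott element $\beta$ of a primitive
$\ell^{\nu}$-th root of unity.

For an $\F_{\ell}$-vector space $V$, let $K_{\et}(V,n)$ be the motivic space
representing $H^n_{\et}(-;V)$. It inverts $U\times i$ by Lemma \ref{moore}. It
inverts $U\times b$ because the Kummer class generates the reduced cohomology of
$\Gm$. Hence $K_{\et}(V,n)$ is Bott-local.

\section{\'Etale descent for Bott-local spaces}
\subsection{Descent in high degrees}
In this subsection $\nu=1$. Let $L_v$ be the localization of pointed motivic spaces
at the maps $v\wedge U_+$. It is compatible with smash products, and pointed
Bott-local spaces are $v$-local.

We use four theorems. Let $F$ be a perfect field over $\Lambda$ of finite
$\ell$-cohomological dimension.
\begin{enumerate}
\item[(a)] $H^p(F;\Zl(q))$ equals $H^p_{\et}(F;\mu_{\ell}^{\otimes q})$ for $p\leq q$
and vanishes for $p>q$ \cite{voevodsky}.
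\item[(b)] After localization at $\ell$, the $n$-th slice of the sphere spectrum is
a finite sum of spectra $\Sigma^{a,n}HG$, with $a\geq0$ and $G$ a finitely generated
$\Z_{(\ell)}$-module \cite[\S2]{rso}.
\item[(c)] If $E$ is a bounded below motivic spectrum, the slice filtration on
$\pi_{\ast,\ast}(E/\ell)$ is separated \cite[Theorem 1.1]{beo}. The hypothesis there
that $\rho$ be nilpotent holds because $F$ is not formally real.
\item[(d)] For a pointed motivic space $Y$ and $m\geq2$, the fibre of
$T^{\wedge m}\wedge Y\to\uMap_{\ast}(T,T^{\wedge m+1}\wedge Y)$ is
$(2m-2)$-connected after localization at $\ell$. This follows from
\cite[Theorem 6.3.1]{abh}, since $T^{\wedge m}\wedge Y$ is weakly
$S^{2m,m}$-cellular.
\end{enumerate}

\begin{lemma}\label{null}
Let $F$ be a field over $\Lambda$ with $\mathrm{cd}_{\ell}F\leq d$, and put
$P_d=\Sigma^{3d+16}P$. Let $Z$ be a nonempty finite \'etale $F$-scheme, let
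$Z^{\diamond}$ be the cofibre of $Z_+\to S^0$, and let
$\iota:S^0\to A=(Z^{\diamond})^{\wedge d+2}$ be the canonical map. Then
$L_v(\iota\wedge P_d)$ is null.
\end{lemma}
\begin{proof}
Consider
$f=\iota\wedge v^d:P\wedge S^d\to Y=A\wedge P\wedge\Gm^{\wedge d}$.
Since $L_v$ identifies $T\wedge P$ with $S^2\wedge P$, it suffices to show that
$T^{\wedge d+8}\wedge f$ is null. Assume first that $F$ is perfect.

The space $A$ is built from finitely many finite \'etale schemes, which are stably
self-dual. Over a separable closure it is a wedge of $(d+2)$-spheres. Let $V$ be
its reduced $\F_{\ell}$-homology there. Applying (a) to the finite extensions of
$F$, we get for $n\geq0$
$$\pi_{j,-d}(\Sigma^{a,n}H\Zl\wedge A)\cong
H^{a-j+d+2}_{\et}(F;V\otimes\mu_{\ell}^{\otimes n+d}).$$
This vanishes for $a\geq0$ and $j\leq1$. As $A$ and its dual are effective,
smashing with $A$ commutes with slices. By (b) and (c),
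$\pi_{j,-d}(\Sigma^{\infty}A/\ell)=0$ for $j\leq1$. So $f$ is stably null, and by
compactness $T^{\wedge m}\wedge f$ is null for large $m$.

The source of $T^{\wedge m}\wedge f$ has two cells $S^j\wedge\Gm^{\wedge m}$, with
$j\leq m+d+6$. Its target is $\ell$-local because of the factor $P$. Taking
$\Gm$-loops preserves connectivity \cite{morel}. Hence for $m\geq d+8$ every map from
this source to the fibre in (d) is null. So if $T^{\wedge m+1}\wedge f$ is null, then
so is $T^{\wedge m}\wedge f$, and we can descend to $m=d+8$.

Let now $F$ be imperfect of characteristic $p$. By compactness,
$T^{\wedge d+8}\wedge f$ is null over $F^{1/q}$ for some power $q$ of $p$. The $q$-th
power isomorphism $F^{1/q}\to F$ carries $Z_{F^{1/q}}$ to $Z$ and $\zeta_n$ to
$\zeta_n^q$. So it carries $b$ to $b\circ[q]$, and $f$ to its composite with the
degree $q^d$ map of $P\wedge S^d$. The latter is an equivalence.
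\end{proof}

\begin{prop}\label{high}
Let $U$ be bounded, with $\mathrm{cd}_{\ell}\leq d$ for all residue fields. Let $X$
be a pointed Bott-local space over $U$ and let $V_{\bullet}\to U$ be an \'etale
hypercover. Then the fibre $N$ of $X\to X^{|V_{\bullet}|}$ satisfies
$\Omega^{3d+22}N\simeq\ast$.
\end{prop}
\begin{proof}
Let $B$ be the cofibre of $|V_{\bullet}|_+\to S^0$, so that $N=\uMap_{\ast}(B,X)$. We
claim that $L_v(P_d\wedge B)\simeq\ast$. Granting this, $\ell$ acts bijectively on
$\pi_nN(U')$ for $n\geq3d+22$ and $U'\in\Sm/U$. These groups then vanish by Lemma
\ref{complete}.

Suppose $U=\Spec F$. Then $B$ comes from a pointed simplicial discrete Galois set
whose underlying space is contractible. Write it as the filtered union of its
finite invariant subcomplexes $B_{\alpha}$. Every $B_{\alpha}$ is contained in some
$B_{\alpha'}$ such that the inclusion is null over a finite Galois extension $Z$ of
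$F$. The inclusion then factors through $B_{\alpha}\to Z^{\diamond}\wedge B_{\alpha}$.
Take $d+2$ successive inclusions of this kind and a common $Z$. Their composite
factors through $\iota\wedge B_{\alpha}$. By Lemma \ref{null}, every object of the
filtered diagram $L_v(P_d\wedge B_{\alpha})$ maps to a later one by a null map. So
this diagram is a zero ind-object, and its colimit is contractible.

In general we use induction on $\dim U$, as in \cite[\S2.1]{abeh}. Put
$Y=P_d\wedge B$. Suppose $U$ is local, with closed point $s$ and open complement $j$.
The gluing theorem \cite[\S3, Theorem 2.21]{mv} gives a cofibre sequence
$j_{\sharp}j^{\ast}Y\to Y\to s_{\ast}s^{\ast}Y$. The pointed functors $j_{\sharp}$ and
$s_{\ast}$ preserve colimits and satisfy the projection formula, so they preserve
$L_v$-equivalences. Hence $L_v$ kills the outer terms, and therefore $Y$.

Finally let $U$ be arbitrary. Pullback to a local ring of $U$ commutes with $L_v$,
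because the source and target of $v$ are compact. So for $U'\in\Sm/U$ the Zariski
sheaf $(L_vY)(U'\times_U-)$ on $U$ has contractible stalks. It is contractible since
$U$ is noetherian of finite dimension.
\end{proof}

\subsection{Descent in low degrees}
For a finite \'etale cover $Z\to U$, let $E_Z$ be the realization of its \v{C}ech
nerve. As a Nisnevich sheaf it is the image of $Z$ in $U$. The next lemma removes
the dependence on $d$.

\begin{lemma}\label{low}
Let $U$ be bounded and let $Z=\Spec\Oh_U[t]/(f)$ be \'etale over $U$, with $f$ monic
of degree $n$. Suppose that $n$ is prime to $\ell$, or that $f=t^{\ell}-a$. Let $N$
be a pointed Bott-local space over $U$ with $N_Z\simeq\ast$ and
$\Omega^3N\simeq\ast$. Then $\Omega N\simeq\ast$.
\end{lemma}
\begin{proof}
The hypotheses are stable under smooth base change. So it suffices to show that
every $g\in\pi_1N(U)$ is trivial. Write $\xi=\xi_g$.

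Let $Y\in\Sm/U$ and let $D\subset Y$ be closed. Suppose that every point of $D$
lifts to $Z\times_UY$ without extension of the residue field. Then $Y$ is the union
of its Nisnevich subsheaves $Y-D$ and $E_Z\times Y$. Since $N$ is contractible on
everything that maps to $E_Z$, we get
\begin{equation}\label{extend}
N(Y)\simeq N(Y-D).
\end{equation}

{\em The case of degree prime to $\ell$.} Let $\varphi(s,t)=s^nf(t/s)$, let
$Y=\A^2-0$, pointed at $(0,1)$, and let $D$ be the zero locus of $\varphi$. It maps to
$Z$ by $t/s$. By (\ref{extend}) and (\ref{spheres}),
$$\Map_{\ast}(Y-D,N)\simeq\Omega^3N(U)\simeq\ast.$$
Hence $\xi\circ\varphi$ is null. Its restriction to the axis $s=0$ is $\xi\circ[n]$,
so $g^n=1$. Then $g$ lies in the image of a homomorphism from $\Z[1/\ell]$, and $g=1$
by Lemma \ref{complete}.

{\em The Kummer case.} Let $R\subset\A^{\ell}-0$ be the torus of units of $\Oh_Z$. A
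nonzero nonunit of $\kappa[t]/(t^{\ell}-a)$, for a field $\kappa$, exists only if
this algebra is split. So (\ref{extend}) applies to $R\subset\A^{\ell}-0$ and gives
\begin{equation}\label{torus}
\Map_{\ast}(R,N)\simeq\Omega^{2\ell-1}N(U)\simeq\ast.
\end{equation}
Choose a pointed null-homotopy $H$ of $\xi\circ\Nm$, where $\Nm:R\to\Gm$ is the norm.
It defines a pointed map $h:\ker(\Nm)\to\Omega N$. We compute the value of $h$ at the
scalar $\zeta_1$ in two ways.

Let $\sigma$ be the automorphism of $\Oh_Z$ with $\sigma t=\zeta_1t$. By
(\ref{torus}), the pointed map $R\to\Omega N$, $z\mapsto h(\sigma z/z)$, is null.
Evaluating it at $t\in R(U)$ gives $h(\zeta_1)=1$ in $\pi_1N(U)$.

On the scalars $\Gm\subset R$, the homotopy $H$ is a null-homotopy of
$\xi\circ[\ell]$. Since $N$ is Bott-local, both $\xi$ and this null-homotopy extend
to $\Gh$. Thus $h|_{\mu_{\ell}}$ extends to the fibre of $[\ell]:\Gh\to\Gh$. This fibre
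is the groupoid of pairs $(u,x)\in\Gm\times\Z[1/\ell]$ with $u^{\ell}e(x)=1$, in which
$y\in\Z[1/\ell]$ joins $(u,x)$ to $(ue(y),x-\ell y)$. In particular $y=-1/\ell$ joins
$(\zeta_1,0)$ to $(1,1)$. The latter point is the image of the loop $b$ under the
boundary map, so its value is $(\xi\circ b)^{\pm1}=g^{\pm1}$. Hence $g=1$.
\end{proof}

\begin{prop}\label{finite}
Let $Z\to U$ be a finite \'etale cover and let $X$ be a pointed Bott-local space over
$U$. Then $\Omega X\to(\Omega X)^{E_Z}$ has contractible fibre over the base point.
\end{prop}
\begin{proof}
The assertion says that the suspension of the cofibre of $(E_Z)_+\to S^0$ is Bott
equivalent to a point. This is stable under base change. So we may assume that $U$
is of finite type over $\Lambda$, hence bounded.

Call a cover $Z\to U$ {\em good} if $\Omega N_Z\simeq\ast$ implies
$\Omega N\simeq\ast$ for every pointed Bott-local $N$ over $U$. The fibre of
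$X\to X^{E_Z}$ is contractible over $Z$, so it suffices to show that every cover is
good.

Let $Z$ be as in Lemma \ref{low}, suppose $\Omega N_Z\simeq\ast$, and let $N'$ be the
fibre of $N\to N^{E_Z}$. Then $N'_Z\simeq\ast$, and $\Omega^jN'\simeq\ast$ for large
$j$ by Proposition \ref{high}. Applying Lemma \ref{low} to $\Omega^jN'$ for decreasing
$j$, we get $\Omega N'\simeq\ast$. Since $(\Omega N)^{E_Z}\simeq\ast$, it follows that
$\Omega N\simeq\ast$. So $Z$ is good.

A composite of good covers is good. So is a cover which is Zariski locally good, or
which is refined by a good cover. We may thus assume that $Z$ is a torsor under a
finite group. A Sylow $\ell$-subgroup factors it into $\Zl$-torsors and a cover of
degree prime to $\ell$. Zariski locally, the former are Kummer covers. The latter is
locally monogenic, since all residue fields are infinite.
\end{proof}

\paragraph{The main result}
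We can now pass from finite covers to all \'etale covers.

\begin{proof}[Proof of Theorem \ref{A}]
Replace $S$ by $U$, so that $X$ is pointed by $x$. By Proposition \ref{finite},
$G=\Omega^2X$ has descent for finite \'etale covers. A Nisnevich sheaf with this
property is an \'etale sheaf \cite[Theorem B.7.6.1]{sag}.

Suppose $S$ is bounded, and restrict to the small \'etale site of a smooth
$S$-scheme. By Proposition \ref{high}, $\Omega^jG$ is a hypersheaf there for large $j$.
So the fibre of the hypercompletion map of $G$ is a truncated group object. It is
also $\infty$-connected, hence contractible. Thus $G$ is a hypersheaf.

In both cases sheafification commutes with loops, which settles $n\geq2$. It also
shows that the fibre $\Phi$ of $\Omega X\to\Omega X_{\et}$ is a discrete Nisnevich sheaf
of groups with trivial \'etale stalks. For a finite \'etale cover $Z\to U'$ in $\Sm/S$,
the maps $\Phi\to\Phi^{E_Z}$ and $\Omega X\to(\Omega X)^{E_Z}$ over $U'$ have the same
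fibre. So $\Phi(U')\to\Phi(Z)$ is injective by Proposition \ref{finite}. Hence the
Nisnevich stalks of $\Phi$ inject into its \'etale stalks, and $\Phi$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{oneweight}]
Let $X=\Omega^{\infty}\Sigma^{m+1,q}E/\ell^{\nu}$, so that
$\pi_jX(U)=E^{m+1-j,q}(U;\Zln)$. It inverts $U\times i$ by Lemma \ref{moore}. After
splitting off $X(U)$, the map induced by $U\times b$ on $\pi_j$ is
$\beta:E^{m-j,q-1}(U;\Zln)\to E^{m-j,q}(U;\Zln)$. Hence $X$ is Bott-local and Theorem
\ref{A} applies.
\end{proof}

\begin{example}\label{example}
Let $C$ be an elliptic curve over an algebraically closed field $k$ of
characteristic different from $\ell$. For connected $U\in\Sm/k$, let $V(U)$ be the
$\F_{\ell}$-vector space with basis the set $\ell\cdot C(U)$. Let $X(U)$ be the groupoid
of \'etale torsors on $U$ under the constant group $V(U)$, and extend $X$ to disjoint
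unions by products.

The group $C(U)$ does not change if $U$ is replaced by $U\times\A^1$ or by a dense
open subset. As each $K_{\et}(V(U),1)$ is Bott-local, $X$ is $\A^1$-invariant and
satisfies the condition of Definition \ref{defn}.

To check Nisnevich descent, let a dense open $U_1\subset U$ and an \'etale map
$U_2\to U$ form a distinguished square. Restriction of torsors to a dense open subset
is fully faithful. For each component $U_2'$ of $U_2$, the map $V(U)\to V(U_2')$ is
split injective. So if a torsor on $U_1$ extends over $U_2$ after enlarging the group,
then it extends without enlarging it, and hence it extends to $U$. Thus $X$ is a
Bott-local motivic space.

We have $\Omega X=V$. Consider the Galois cover $\ell:Z=C\to C$. The basis vector
$\ell\cdot\mathrm{id}\in V(Z)$ is Galois invariant. It does not descend, because
$\mathrm{id}\notin\ell\cdot C(C)$. Hence $\pi_1X(C)\to\pi_1X_{\et}(C)$ is not
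surjective. It follows as well that $\Sigma(E_Z)_+\to\Sigma C_+$ is not a Bott
equivalence, although it is an \'etale local equivalence of connected sheaves.
\end{example}

\section{Algebraic versus \'etale homotopy types}
From now on $k$ is algebraically closed of characteristic different from $\ell$.

\subsection{Rigidity}
Let $X$ be a pointed Bott-local space over $k$ and let $n\geq3$. Put
$M(U)=\pi_nX(U)$, and extend $M$ to essentially smooth schemes by colimits. Let $\Oh$
be the henselization of a smooth $k$-scheme at a closed point. We call a
homomorphism to $M(\Oh)$ {\em negligible} if it is $\ell$ times a homomorphism.

\begin{lemma}\label{line}
Let $D\subset\Pro^1_{\Oh}$ be closed and disjoint from the sections $0$ and $\infty$.
Then $0^{\ast}-\infty^{\ast}:M(\Pro^1_{\Oh}-D)\to M(\Oh)$ is negligible.
\end{lemma}
\begin{proof}
We work over $\Oh$. For an open $Y\supset D$ of $\Pro^1$, let $M_D$ be $\pi_{n-1}$ of the
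fibre of $X(Y)\to X(Y-D)$, with boundary map $\partial:M(Y-D)\to M_D$. The group $M_D$
does not depend on $Y$ and is additive for disjoint unions in $D$.

For $Y=\Pro^1-\infty$, the section $0$ splits $X(Y)\to X(Y-D)$. So every $w\in M_D$ is
$\partial y_0$ for a unique $y_0\in M(\Pro^1-\infty-D)$ with $y_0(0)=0$. Define
$y_{\infty}\in M(\Pro^1-0-D)$ symmetrically. The class $y_{\infty}-y_0$ on $\Gm-D$ has
trivial boundary, so it extends to a class $\lambda(w)\in M(\Gm)$. The extension is
unique, since the map from $\pi_n$ of the fibre to $M(\Gm)$ factors through the zero
map to $M(\Pro^1-\infty)$. The homomorphism $\lambda$ is compatible with rotations and
with enlarging $D$. For $y\in M(\Pro^1-D)$, the class $\lambda(\partial y)$ is the
constant $y(0)-y(\infty)$.

Pull $y$ back along $t\mapsto t^{\ell}$ to a $\mu_{\ell}$-invariant class $y'$. As $D$ is
finite over the strictly henselian ring $\Oh$, its preimage is a disjoint union
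$\coprod_{\zeta\in\mu_{\ell}}\zeta D_1$. Let $w$ be the component of $\partial y'$ on
$D_1$. Evaluating $\lambda(\partial y')$ at $1$ gives
$$y(0)-y(\infty)=\sum_{\zeta\in\mu_{\ell}}\lambda(w)(\zeta)=\ell\cdot\lambda(w)(1).$$
The last equality holds because $\lambda(w)$ extends to $\Gh$, where $\zeta$ is joined
to $1$. Finally, $y\mapsto\lambda(w)(1)$ is a homomorphism.
\end{proof}

We use Morel's transfers \cite{morel}. Let $Y'\subset\A^1_Y$ be finite \'etale over $Y$.
Purity gives a collapse map
$$T\wedge Y_+\longrightarrow\Pro^1_Y/(\Pro^1_Y-Y')\simeq T\wedge Y'_+.$$
By (\ref{spheres}), $M(Y)=\pi_{n-2}\Map_{\ast}(T\wedge Y_+,X)$. As $n\geq3$, we obtain a
homomorphism $M(Y')\to M(Y)$, compatible with base change. If $Y'$ is a disjoint union
of sections, it is the sum map, as one sees by translating each section to zero. As
in \cite{py}, transfers for \'etale maps will suffice.

\begin{lemma}\label{curve}
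Let $\bar{C}$ be a smooth projective curve over $\Oh$ with connected fibres. Let
$s,s'$ be sections of an open subscheme $C\subset\bar{C}$. Then
$s^{\ast}-s'^{\ast}:M(C)\to M(\Oh)$ is negligible.
\end{lemma}
\begin{proof}
Call a divisor $D$ {\em simple} if it is a sum of pairwise disjoint sections of $C$.
Let $D^{\ast}$ be the sum of their pullback maps in $H=\Hom(M(C),M(\Oh))/\ell$.

Two disjoint, linearly equivalent, nonzero simple divisors $D,D'$ are the fibres over
$0$ and $\infty$ of a finite map $f:\bar{C}\to\Pro^1_{\Oh}$. Since $k$ is infinite, there
is an open neighbourhood $Y$ of these two sections such that $f^{-1}Y$ lies in $C$, is
\'etale over $Y$, and embeds in $\A^1_Y$. Composing the transfer with Lemma \ref{line}
gives $D^{\ast}=D'^{\ast}$.

A line bundle $L$ of large degree has simple divisors avoiding any given finite set
of closed points. Indeed, apply Bertini's theorem on the closed fibre, lift the
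section, and use Hensel's lemma. Hence $\phi(L)=D^{\ast}$ does not depend on the simple
divisor $D$ of $L$, is additive in $L$, and satisfies $\phi(L(s))=\phi(L)+s^{\ast}$. So
$\phi$ extends to a homomorphism $\Pic(\bar{C})\to H$ sending the class of $s$ to
$s^{\ast}$. It vanishes on $\Pic^0(\bar{C})$, which is $\ell$-divisible because $\Oh$ is
strictly henselian.
\end{proof}

\begin{prop}\label{rigid}
The \'etale sheaf associated with $M/M(k)$ is uniquely $\ell$-divisible.
\end{prop}
\begin{proof}
Let $u$ be a closed point of $U\in\Sm/k$, with henselization $\Oh$. We claim that
$M(U)\to M(\Oh)$, $x\mapsto x-x(u)$, is negligible. This is clear if $\dim U=0$.
Otherwise, after shrinking, $U$ is open in a smooth projective curve with connected
fibres over a smooth $U'$ \cite[XI, 3.3]{sga4}. Over an \'etale neighbourhood of the
image of $u$, choose a section $s$ of $U\to U'$ through $u$. Lemma \ref{curve} for
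$U\times_{U'}\Spec\Oh$ shows that $x\mapsto x-s^{\ast}x$ is negligible. By induction on
the dimension, so is $x\mapsto s^{\ast}x-x(u)$.

The claim applies to every \'etale neighbourhood of $u$. So the kernel of
$M(\Oh)\to M(k)$ is $\ell$-divisible. If $x$ lies in this kernel and $\ell x=0$, choose a
neighbourhood on which $x$ is defined and $\ell x=0$. Then $x=\ell\psi(x)=\psi(\ell x)=0$
for some homomorphism $\psi$. Since stalks at closed points detect isomorphisms of
\'etale sheaves on $k$-varieties, we are done.
\end{proof}

\subsection{Inverting the Bott element}
By Morel's theorems \cite{morel}, the $2$-connected cover $X\two$ of a pointed motivic
space is motivic, and pointed $2$-connected motivic spaces are closed under colimits.
They are generated by the spaces $\Sigma^3U_+$. We write $cW$ for the constant motivic
space on a space $W$. A {\em cohomology equivalence} is a map inducing an isomorphism
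on $H^{\ast}_{\et}(-;\Zl)$.

Call a pointed motivic space {\em topological} if it can be built from the spaces
$K_{\et}(V,n)$ by limits. Such a space is Bott-local. It inverts cohomology
equivalences. Indeed, $R\Gamma_{\et}(U;\Zl)$ is a perfect complex for $U\in\Sm/k$, so
cohomology with coefficients in any $V$ is $\Hom(-,V)$ applied to the same
$\F_{\ell}$-homology.

Every $2$-connected $\ell$-complete space $W$ is $X'(k)$ for a topological $X'$. Indeed,
by \cite{bk} it is the limit of a tower of spaces, each built from finitely many
$K(V,n)$ by principal fibrations. Take the limit of the associated constant \'etale
sheaves.

\begin{prop}\label{compare}
Let $X$ be pointed and Bott-local, and let $W=X(k)\two$. Then $W$ is $\ell$-complete and
$cW\to X\two$ is a cohomology equivalence. If $X'$ is topological with $X'(k)\simeq W$,
then $X\two\simeq X'\two$.
\end{prop}
\begin{proof}
Completeness follows from Lemma \ref{complete}. By Proposition \ref{rigid}, the fibres
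of $cW\to X\two$ on \'etale stalks are simply connected with uniquely $\ell$-divisible
homotopy groups. So the map is an $\F_{\ell}$-homology equivalence on stalks, hence a
cohomology equivalence.

Consequently $cW\to X'$ extends to a map $X\two\to X'\two$. Let $\tilde{X}\to\tilde{X}'$
be its \'etale hypersheafification, with fibre $\Phi$. Proposition \ref{rigid} for $X$
and $X'$ shows that the homotopy sheaves of $\Phi$ are uniquely $\ell$-divisible. So the
$\ell$-th power map of $\Omega^2\Phi$ is an equivalence, and $\pi_j\Phi(U)$ is
$\ell$-divisible for $j\geq2$.

By Theorem \ref{A}, $\pi_j\tilde{X}(U)$ equals $\pi_jX(U)$ for $j\geq3$ and injects into
it for $j=2$. The same holds for $X'$. For $j\geq2$ we get an exact sequence
$$\pi_{j+1}X(U)\longrightarrow\pi_{j+1}X'(U)\longrightarrow\pi_j\Phi(U)
\longrightarrow\pi_jX(U).$$
The last map goes from an $\ell$-divisible group to a complete one, so it is zero. Thus
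$\pi_j\Phi(U)$ is a cokernel of complete groups. Being $\ell$-divisible, it vanishes.
Hence $\Omega^3X\simeq\Omega^3X'$, and $X\two\to X'\two$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(1) Bott equivalences are cohomology equivalences because $K_{\et}(\Zl,n)$ is
Bott-local. Conversely, let $X$ and $X'$ be as in Proposition \ref{compare}. On
$2$-connected spaces the functors $\Map_{\ast}(-,X)$ and $\Map_{\ast}(-,X')$ agree, and
the latter inverts cohomology equivalences.

(3) The realization $\hEt A$ is a pro-object $\{W_s\}$ in $\pi$-finite $\ell$-spaces which
corepresents the maps from $A$ to the corresponding constant \'etale sheaves, see
\cite{galois}. Let $X'$ be the limit of the constant \'etale sheaves on the $W_s$. It is
topological, $X'(U)=\Map(\hEt U,\hEt A)$, and there is a canonical map $A\to X'\two$.

The pro-space $\hEt A$ is $2$-connected with finite cohomology groups. Hence
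$W=\lim W_s=X'(k)$ is $2$-connected and $\colim\,H^{\ast}(W_s;\Zl)\cong H^{\ast}(W;\Zl)$
\cite[\S3.4]{dag}. By Proposition \ref{compare}, the map
$\colim\,H^{\ast}(W_s;\Zl)\to H^{\ast}_{\et}(X'\two;\Zl)$ is therefore bijective. So is its
composite with the map to $H^{\ast}_{\et}(A;\Zl)$. By (1), $A\to X'\two$ is a Bott
equivalence. Thus $A[\beta^{-1}]=X'\two$, which gives the formula.

(2) The localization of pointed $2$-connected motivic spaces at the Bott equivalences
exists by \cite[5.5.4.15, 5.5.4.16]{htt}. The $2$-connected covers of Bott-local spaces
are local objects, which gives uniqueness.

By (1), localizing $cW$ defines a colimit-preserving functor from pointed $2$-connected
$\ell$-complete spaces to local objects. Its right adjoint is evaluation at $k$. By (1)
and Proposition \ref{compare}, it sends $W$ to $X'\two$, where $X'$ is topological with
$X'(k)\simeq W$. So the unit is an equivalence and the functor is fully faithful. By the
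proof of (3), its image contains the localizations of the generators $\Sigma^3U_+$. Hence
it is an equivalence, and every local object is the $2$-connected cover of a Bott-local
space.
\end{proof}

\begin{thebibliography}{99}
\bibitem{sga4} M. Artin, A. Grothendieck, J.-L. Verdier, Th\'eorie des topos et
cohomologie \'etale des sch\'emas, tome 3, Lecture Notes in Math. 305, Springer, 1973.
\bibitem{abeh} A. Asok, T. Bachmann, E. Elmanto, M. J. Hopkins, Unstable motivic and
real-\'etale homotopy theory, arXiv:2501.15651.
\bibitem{abh} A. Asok, T. Bachmann, M. J. Hopkins, On $\Pro^1$-stabilization in unstable
motivic homotopy theory, arXiv:2306.04631.
\bibitem{bachmann} T. Bachmann, Rigidity in \'etale motivic stable homotopy theory,
Algebr. Geom. Topol. 21 (2021).
\bibitem{bbx} T. Bachmann, R. Burklund, Z. Xu, Motivic stable stems and Galois
approximations of cellular motivic categories, arXiv:2503.12060.
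\bibitem{beo} T. Bachmann, E. Elmanto, P. A. {\O}stv{\ae}r, On \'etale motivic spectra and
Voevodsky's convergence conjecture, arXiv:2003.04006.
\bibitem{bk} A. K. Bousfield, D. M. Kan, Homotopy limits, completions and localizations,
Lecture Notes in Math. 304, Springer, 1972.
\bibitem{cm} D. Clausen, A. Mathew, Hyperdescent and \'etale K-theory, Invent. Math. 225
(2021).
\bibitem{elso} E. Elmanto, M. Levine, M. Spitzweck, P. A. {\O}stv{\ae}r, Algebraic
cobordism and \'etale cohomology, Geom. Topol. 26 (2022).
\bibitem{gabber} O. Gabber, K-theory of Henselian local rings and Henselian pairs,
Contemp. Math. 126 (1992).
\bibitem{hoyois} M. Hoyois, From algebraic cobordism to motivic cohomology, J. Reine
Angew. Math. 702 (2015).
\bibitem{galois} M. Hoyois, Higher Galois theory, J. Pure Appl. Algebra 222 (2018).
\bibitem{levine} M. Levine, Inverting the motivic Bott element, K-Theory 19 (2000).
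\bibitem{htt} J. Lurie, Higher topos theory, Princeton University Press, 2009.
\bibitem{dag} J. Lurie, Derived algebraic geometry XIII: Rational and $p$-adic homotopy
theory, preprint, 2011.
\bibitem{sag} J. Lurie, Spectral algebraic geometry, preprint, 2018.
\bibitem{mattis} K. Mattis, Unstable \'etale motives, arXiv:2507.20320.
\bibitem{morel} F. Morel, $\A^1$-algebraic topology over a field, Lecture Notes in Math.
2052, Springer, 2012.
\bibitem{mv} F. Morel, V. Voevodsky, $\A^1$-homotopy theory of schemes, Publ. Math.
IH\'ES 90 (1999).
\bibitem{py} I. Panin, S. Yagunov, Rigidity for orientable functors, J. Pure Appl.
Algebra 172 (2002).
\bibitem{quick} G. Quick, Stable \'etale realization and \'etale cobordism,
arXiv:math/0608313.
\bibitem{rso} O. R\"ondigs, M. Spitzweck, P. A. {\O}stv{\ae}r, The first stable homotopy
groups of motivic spheres, Ann. of Math. 189 (2019).
\bibitem{serre} J.-P. Serre, Galois cohomology, Springer, 1997.
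\bibitem{suslin} A. Suslin, On the K-theory of algebraically closed fields, Invent. Math.
73 (1983).
\bibitem{thomason} R. W. Thomason, Algebraic K-theory and \'etale cohomology, Ann. Sci.
\'Ecole Norm. Sup. 18 (1985).
\bibitem{voevodsky} V. Voevodsky, On motivic cohomology with $\Z/l$-coefficients, Ann. of
Math. 174 (2011).
\end{thebibliography}

\end{document}
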